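\documentclass[11pt]{amsart}
\usepackage{amssymb}
\def\op#1{\operatorname{#1}}
\def\ord{\op{ord}}\def\Ad{\op{Ad}}\def\ad{\op{ad}}
\def\Gr{\op{Gr}}\def\gr{\op{gr}}\def\res{\op{res}}
\def\bO{\mathbb O}\def\bK{\mathbb K}\def\bZ{\mathbb Z}\def\bQ{\mathbb Q}
\def\bW{\breve W}\def\bV{\mathbf V}\def\bv{\mathbf v}
\def\ft{\mathfrak t}\def\fj{\mathfrak j}\def\fc{\mathfrak c}
\def\fu{\mathfrak u}\def\fa{\mathfrak a}\def\fz{\mathfrak z}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cF{\mathcal F}
\def\cI{\mathcal I}\def\cL{\mathcal L}\def\cP{\mathcal P}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\title[Transfer principle with wild ramification]{Transfer Principle for the Fundamental Lemma with Wild Ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{Introduction}

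This paper extends the transfer principle of Cluckers, Hales and Loeser \cite{CHL} to small residual characteristic. Their theorem carries the fundamental lemma for Lie algebras, weighted or not, from positive characteristic to characteristic zero once the residual characteristic $p$ exceeds an unspecified bound. Waldspurger \cite{W1,W2} obtained such a transfer for large $p$ by harmonic analysis. Both arguments take place in a range where every maximal torus is tamely ramified. When $p$ divides the order of the Weyl group, the wild tori of the two fields no longer correspond. The leading terms of the root values then fail to determine even the dimension of an affine Springer fiber.

We prove the transfer principle for every \emph{pretty good} prime. This means every $p$ for general linear and unitary groups, every odd $p$ for symplectic and orthogonal groups, $p\ge5$ for $G_2,F_4,E_6,E_7$, and $p\ge7$ for $E_8$. Neither the ramification of the field nor that of the element is restricted. Each regular semisimple stable class over one field has a partner over the other with the same weighted orbital integrals, up to a common normalizing factor. Their affine Springer fibers, and all the Arthur truncations of these, have isomorphic cohomology as Frobenius modules. The precise statements are Theorem \ref{main} (for cohomology and integrals) and Theorem \ref{transfer} (for the weighted fundamental lemma). Some hypothesis on $p$ is needed in Theorem \ref{main}, as we show in Section \ref{range}. We do not treat primes that are not pretty good.

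We join the two fields by the family over the affine line introduced by Bando \cite{Ba}, and show that the cohomology is constant along it. The proof raises the depth of a lattice condition step by step and descends to Levi subgroups. For tame elements this strategy is that of Waldspurger, DeBacker \cite{DB}, Kim and Murnaghan \cite{KM}, and, in geometric form, Tsai \cite{Ts}. It stops at factors of type $A_{n-1}$ with $p\mid n$. There we continue by imposing lattice conditions on MacLane's key polynomials \cite{Ma} evaluated at the element. These play the role of the simple strata of Bushnell and Kutzko \cite{BK}. The weights are treated through the truncation of Chaudouard and Laumon \cite{CL}.

For large $p$, the fundamental lemma in positive characteristic is due to Ng\^o \cite{Ngo}, and its weighted form to Chaudouard and Laumon \cite{CL} and Halleck-Dub\'e \cite{HD}. For the unweighted lemma on groups, Hales \cite{Ha} removed the restriction on $p$ in characteristic zero, and \cite{CCH} transfers the whole Hecke algebra for large $p$. Bartling and Ito \cite{BI} reach every positive characteristic by close fields. Their comparison of affine Springer fibers needs a $p$-adic field whose ramification is large in terms of the element, so it does not apply to a fixed field such as $\bQ_p$. Witt vector affine Springer fibers are studied in \cite{Chi} and \cite{NV}; the latter also interpolates between the two characteristics.

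\section{A family of local fields}

\subsection{Notation}
Let $k$ be a finite field of characteristic $p$, and put $W=W(k)$ and $\bW=W(\bar k)$. Let $G$ be a connected reductive group scheme over $W$. Fix a maximal torus $T$ contained in a Borel subgroup, with roots $\Phi$ and Weyl group $\Omega$. Over each local field with residue field $k$, this gives an unramified group with a hyperspecial subgroup.

\emph{We assume throughout that $p$ is pretty good}: for every subset $\Psi\subset\Phi$, the groups $X^*(T)/\bZ\Psi$ and $X_*(T)/\bZ\Psi^\vee$ have no $p$-torsion. Then $p$ is good, and centralizers of elements of the Lie algebra are smooth \cite{He}. The roots vanishing at a field-valued point of $\ft$ form a Levi subsystem, whose Weyl group is the stabilizer of the point \cite{St}.

\subsection{The family}
Let $F_1$ be a local field of characteristic zero with residue field $k$, integers $O$ and uniformizer $\varpi$. Put $F_0=k((t))$. Let $S=\op{Spec}k[z^{1/p^\infty}]$ and $\bar S=S_{\bar k}$. For a perfect ring $R$ over $S$, put $W_O(R)=W(R)\otimes_WO$ and
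\[
\bO(R)=W_O(R)[[t]]/(\varpi-[z]t),\qquad \bK(R)=\bO(R)[1/t].
\]
Each element of $\bO(R)$ has a unique expansion $\sum[a_i]t^i$. If $R$ is a field, then $\bO(R)$ is a complete discrete valuation ring. The fibers of $\bK(S)$ at $z=0,1$ are $F_0,F_1$. We normalize $\ord t=1$. An element whose order is the same finite number at all geometric points is a unit.

Write $\bO_N,\bK_N$ for the rings obtained by adjoining $u=t^{1/N}$. The group scheme $\mu_N$ acts on them by scaling $u$. We allow $p\mid N$.

For reductive $J$ over $\bW$, let $\Gr_J$ be the affine Grassmannian formed with $\bO_N$ and $\bK_N$. It is an increasing union of perfections of projective $\bar S$-schemes; see \cite{Ba}. For $GL_d$ one can also deduce this from \cite{BS}. Indeed, $\bO_N/u^c$ is the cokernel of the isogeny $\varpi-[z]u^N$ of $W_O[u]/u^c$. So bounded $\bO_N$-lattices are the $u$-stable Witt vector lattices that contain the image of this isogeny. As usual, an inclusion of reductive groups induces a closed immersion of Grassmannians.

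\subsection{Averaging}\label{avg}
Let $m$ be prime to $p$, and let $k'/k$ be a finite extension containing $\mu_m$. The group $\Gamma=\op{Gal}(k'((t^{1/m}))/k((t)))$ acts on $\bK_m(S_{k'})$ with invariants $\bK(S)$. Its inertia subgroup is $\mu_m$. There is $a\in W(k')$ with $\sum_{g\in\Gamma}g(a)=1$. The formula $x\mapsto\sum g(a)g(x)$ retracts any affine space over $W(k')$ with a semilinear action onto its fixed points. We call this \emph{averaging}.

\subsection{Constant complexes}\label{const}
Fix $\Lambda=\bZ/\ell^n$ with $\ell\ne p$. A bounded complex of \'etale $\Lambda$-sheaves on $\bar S$ is \emph{constant} if its cohomology sheaves are constant. Constant sheaves on $\bar S$ have no higher cohomology. They are therefore stable under extensions, as well as under kernels, cokernels and filtered colimits. So constancy passes through triangles and convergent spectral sequences. The stalks of a constant sheaf at $0$ and $1$ are both identified with its global sections.

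We write $\pi$ for any projection to $\bar S$. For a scheme that is only locally of perfectly finite type, $R\pi_!$ is the colimit over its quasi-compact open subsets.

\section{Key polynomials}

\subsection{Nodes}
Fix $m$ prime to $p$. Let $K$ be $\bK_m(\bar S)$ or one of its geometric fibers, and let $R$ be its residue ring. We recall MacLane's construction in a form that does not depend on $K$.

A \emph{node} $\nu$ consists of a monic $\phi_\nu\in\bW[t^{\pm1/m}][x]$, a basis $\cB_\nu$ of the polynomials of smaller degree, rational numbers $v(B)$ for $B\in\cB_\nu$, and a starting level $s_\nu$. The \emph{monomials} $t^aB$, with $a\in\frac1m\bZ$, will have distinct values $a+v(B)$, which fill out a cyclic group. For $s\ge s_\nu$, filter $K[x]$ by
\[
v_{\nu,s}\Bigl(\sum a_{B,i}B\phi_\nu^i\Bigr)=\min\,(\ord a_{B,i}+v(B)+is).
\]

A \emph{root} node has $\phi_\nu=x$, $\cB_\nu=\{1\}$ and $v(1)=0$. Let $r>s_\nu$ be rational; at a root we also allow $r=s_\nu$. Let $b\ge1$ be minimal such that $br$ is the value of a monomial $t^aB_0$. The \emph{child} of $(\nu,r)$ indexed by $c\in\bar k^\times$ is given by
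\[
\phi_c=\phi_\nu^b-[c]t^aB_0,\qquad \cB_c=\{B\phi_\nu^i: B\in\cB_\nu,\ i<b\},\qquad s_c=br,
\]
with $v(B\phi_\nu^i)=v(B)+ir$. The child indexed by $c=0$ has the same data as $\nu$, with starting level $r$. All our nodes descend from a root.

\begin{lemma}\label{maclane}
Each $v_{\nu,s}$ is a ring filtration. For $s>s_\nu$, or for a root, its graded ring is $\Delta_\nu[X]\otimes_{\bar k}R$, where $X$ is the symbol of $\phi_\nu$. Here $\Delta_\nu$ is a graded $\bar k[t^{\pm1/m}]$-algebra independent of $K$. As a graded $\bar k$-algebra it is a Laurent polynomial ring in one variable. For a child $c$ of $(\nu,r)$ we have $v_{c,s_c}=v_{\nu,r}$.
\end{lemma}

\begin{proof}
We use induction, the case $c=0$ being clear. The symbol $X^b-ct^aB_0$ of $\phi_c$ is monic. Division by it shows that the $B\phi_c^i$, for $B\in\cB_c$, have symbols forming a basis. This gives $v_{c,s_c}=v_{\nu,r}$.

For $B,B'\in\cB_c$, write $BB'=q\phi_c+q'$ by division. Both terms have value at least $v(B)+v(B')$, and the first becomes negligible when the level of $\phi_c$ is raised. Hence $v_{c,s}$ is a ring filtration, and $\Delta_c=\Delta_\nu[X]/(X^b-ct^aB_0)$. Each nonzero graded piece of this ring is a line spanned by a unit.
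\end{proof}

\subsection{The tree of a polynomial}\label{tree}
Say that a monic $f$ of degree $n\deg\phi_\nu$ is \emph{adapted} to $(\nu,s)$ if $v_{\nu,s}(f)=ns$. The algebra $K[x]/(f)$ is then filtered, with orthogonal basis $B\phi_\nu^i$ for $i<n$.

Let $K$ be the fiber at $0$ or $1$. Let $f$ be monic and separable, of degree greater than one, with zeros of order at least $s_0$. Attach $f$ to the root with starting level $s_0$. Suppose that $f_\nu$, of degree $n_\nu\deg\phi_\nu$, has been attached to $\nu$. If $n_\nu=1$, we call $\nu$ a \emph{leaf}. Otherwise there is a largest $r_\nu$ such that $f_\nu$ is adapted to $(\nu,r_\nu)$. The symbol of $f_\nu$ at this level factors as
\[
X^{n_0}\prod_{c\ne0}(X^b-ct^aB_0)^{n_c},\qquad n_0<n_\nu.
\]
By Hensel's lemma, $f_\nu=\prod f_c$ accordingly. We attach each $f_c\neq1$ to the child $c$. Its symbol at level $s_c$ is that of $\phi_c^{n_c}$, so $r_c>s_c$ unless $c$ is a leaf.

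The resulting tree is finite. Along an infinite branch, $n_\nu\ge2$ would become constant, with $b=1$. The $r_\nu$ would then increase in a cyclic group, so $f_\nu=\lim\phi_\nu^{n_\nu}$ would be a power, which is impossible.

At a leaf $\beta$ we have
\begin{equation}\label{leaf}
f_\beta=\phi_\beta+g_\beta,\qquad \deg g_\beta<\deg\phi_\beta,\qquad v(g_\beta)>s_\beta.
\end{equation}
The algebra $K[x]/(f_\beta)$ has graded ring $\Delta_\beta$. So it is a totally ramified field extension of $K$, filtered by its valuation.

\begin{lemma}\label{deform}
Fix this tree. Choose any $g_\beta$ over $\bK_m(\bar S)$ satisfying \eqref{leaf}. Let $f_\nu$ be the product of the $f_\beta$ over the leaves descending from $\nu$, and put $\cA_\nu=\bK_m(\bar S)[x]/(f_\nu)$. If $\nu$ is not a leaf, then $f_\nu$ is adapted to $(\nu,s)$ for $s_\nu\le s\le r_\nu$, with the same symbol as the original polynomial. Moreover $\cA_\nu$, filtered at level $r_\nu$, is the product of the $\cA_c$ filtered at the levels $s_c$.
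\end{lemma}

\begin{proof}
Work from the leaves to the root. The symbol of $f_\nu$ at level $r_\nu$ is the product of those of the $f_c$ at the levels $s_c$. At lower levels it is that of $\phi_\nu^{n_\nu}$. The map $\cA_\nu\to\prod\cA_c$ is an isomorphism on graded rings, by the Chinese remainder theorem. By completeness it is a filtered isomorphism.
\end{proof}

The construction commutes with Frobenius, and with multiplication of $t^{1/m}$ and $x$ by Teichm\"uller units. These operations carry trees to trees, and match the $\phi_\nu$ and the $B$ up to Teichm\"uller units.

\section{Families of conjugacy classes}

\subsection{Stable classes}
Let $F$ be a local field with residue field $k$. We represent a regular semisimple stable class by an element $\delta\in\ft(F^{\rm sep})$ on which no root vanishes and whose $\Omega$-orbit is Galois stable. We assume that $\delta$ is integral. Write $g(\delta)=w_g\delta$ with $w_g\in\Omega$. The operators $w_g^{-1}g$ define the \emph{twisted action} of the Galois group on $\ft$, $X_*(T)$ and $\Phi$.

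Let $G'$ be a reductive group over $W$ whose maximal torus is identified with $T$ over $\bW$. We call $G'$ \emph{subordinate} to $\delta$ if two conditions hold. Its roots, with their coroots, form a subset $\Phi'\subset\Phi$. Its Galois action on $T$ differs from the twisted action by elements of its Weyl group $\Omega'$. All the groups that occur in the weighted fundamental lemma at $\delta$ are subordinate to $\delta$, and $p$ is pretty good for them.

\begin{lemma}\label{split}
Let $\Psi\subset\Phi$ be a Levi subsystem. Let $\mathfrak s$ be a summand of $\ft_{\bW}$ that contains $\Psi^\vee$ and has a complement killed by $\Psi$. Suppose that both are stable under the twisted action, and that wild inertia acts on $\mathfrak s$ through $\Omega(\Psi)$. Then there is a decomposition $\mathfrak s=\fc\oplus\bigoplus\ft_j$, compatible with the twisted action and indexed by the irreducible components $\Psi_j$, with these properties. The coroots of $\Psi_j$ lie in $\ft_j$, and its roots kill the other summands.
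\begin{enumerate}
\item If $\Psi_j$ has type $A_{n-1}$ with $p\mid n$, then $\ft_j$ is the diagonal algebra of $\mathfrak{gl}_n$. The twisted action permutes the coordinates of these summands, up to one sign for each $j$.
\item Otherwise the roots of $\Psi_j$ span $\ft_j^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (2) the Cartan matrix is invertible over $\bW$, and the span of the coroots splits off canonically. So assume that all components are as in (1). Let $\fz\subset\mathfrak s$ be the kernel of $\Psi$.

The simple roots are part of a basis of $\mathfrak s^*$. We may therefore lift the first fundamental coweight of $\Psi_j$ to $e_{j,1}\in\mathfrak s$. Let $e_{j,1},\dots,e_{j,n}$ be its orbit under $\Omega(\Psi_j)$, and put $z_j=\sum_ie_{j,i}\in\fz$. Changing the lift changes $z_j$ by an arbitrary element of $n\fz$. The action on $\fz$ is tame. It permutes these cosets up to signs, which record the diagram automorphisms. By averaging we choose the $z_j$ compatibly with this action.

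Modulo $p$, the element $z_j$ is a nonzero combination of the simple coroots of $\Psi_j$. The simple coroots are independent modulo $p$, so the $z_j$ span a summand of $\fz$. Take for $\fc$ an invariant complement, and for $\ft_j$ the span of the $e_{j,i}$.
\end{proof}

We speak of \emph{matrix factors} in case (1) and of \emph{Lie factors} in case (2). For odd $p$ the signs are Teichm\"uller units. For $p=2$ the sign character of the stabilizer of $j$ is unramified. By Hilbert 90 we then remove the signs by rescaling the coordinates of each $\ft_j$ by a unit.

\subsection{A tower of Levi subsystems}
Apply the lemma to $(\ft,\Phi)$, and say that the summands are \emph{born} at level $0$. For a Lie factor $j$, let $r_j$ be the order of the component $\delta_j$, and let $Y_j\in\ft_j(\bar k)$ be its leading coefficient. The roots of $\Psi_j$ that kill $Y_j$ form a proper Levi subsystem $\Psi_j^+$. Wild inertia preserves leading coefficients, so it fixes $Y_j$ and acts on $\ft_j$ through $\Omega(\Psi_j^+)$. Apply the lemma to $(\ft_j,\Psi_j^+)$ and the stabilizer of $j$, and transport the result along the Galois orbit of $j$. The new summands are born at level $r_j$. A new Lie factor $j'$ has $r_{j'}>r_j$.

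We repeat this until no Lie factors remain. Then $\ft$ is a sum of central summands $\fc_a$ and matrix factors $\ft_j$. The order of each component of $\delta$ is at least its birth level.

For a matrix factor, let $f_j$ be the monic polynomial whose zeros are the coordinates of $\delta_j$. The orbits of wild inertia on these zeros are called \emph{blocks}. A block $\beta$ has size $d_\beta$, a power of $p$. The blocks define a Levi subsystem $\Phi_L$ of type $\prod A_{d_\beta-1}$, stable under the twisted action. Modulo $\Omega_L$, this action factors through a group $\Gamma$ as in \ref{avg}.

Form the tree of $f_j$, with the root starting at the birth level of $j$. Its leaves are the blocks. Enlarge $k'$ to contain the constants in the trees. The image of $\delta$ in $\ft/\Omega_L$ is the $\Gamma$-fixed tuple $((\delta_a),(f_\beta))$.

Every subordinate group has $\Phi_L\subset\Phi'$. Indeed, let $\Psi$ be the union of the matrix factors. Wild inertia acts through $\Omega'\cap\Omega(\Psi)=\Omega(\Phi'\cap\Psi)$, and a subsystem of $A_{n-1}$ is given by a partition of the coordinates.

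\subsection{The family}\label{family}
Now let $F$ be $F_0$ or $F_1$. Call a tuple $((\delta_a),(f_\beta))$ \emph{admissible} if two conditions hold. Each $f_\beta$ satisfies \eqref{leaf}. Each $\delta_a$ has order at least its birth level, with the same coefficient at that level as the original one.

The admissible tuples form an affine space. Over the other field, the $\Gamma$-fixed admissible tuples are Zariski dense, so we can choose one with all $f_\beta$ separable. Interpolate the Teichm\"uller digits of the coefficients linearly in $z$, and average. We obtain a $\Gamma$-fixed admissible tuple $\mathbf a$ over $\bK_m(S_{k'})$ with these two tuples as its fibers at $0$ and $1$.

\begin{lemma}\label{leading}
At every geometric point of $S$, a lift of $\mathbf a$ to $\ft$ has $j$-component of order $r_j$ and leading coefficient $Y_j$, for each Lie factor $j$. The product of the root values over $\Phi\setminus\Phi_L$ is a unit of $\bK_m(\bar S)$.
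\end{lemma}

\begin{proof}
Only the central summands and matrix factors born from $j$ contribute at level $r_j$. The contribution of a central summand is prescribed. That of a matrix factor is a scalar, determined by the symbol at the root of its tree, which is unchanged by Lemma \ref{deform}. It follows that each root in $\Psi_j\setminus\Psi_j^+$ has value of order $r_j$. The other roots outside $\Phi_L$ contribute the resultants of distinct $f_\beta$. These are units by Lemma \ref{deform}.
\end{proof}

Thus both ends of the family are regular semisimple. The discriminants of the $f_\beta$ need not have constant order, and other fibers may be inseparable.

\subsection{The Kostant section}\label{kostant}
Let $M$ be subordinate, and let $L\subset M_{\bW}$ be the Levi subgroup with roots $\Phi_L$. The $d_\beta$ are powers of $p$, so $X^*(T)/\bZ\Phi_L$ and $X_*(T)/\bZ\Phi_L^\vee$ are torsion free. Hence $Z(L)$ is a torus and $L_{\rm der}=\prod SL_{d_\beta}$. Each factor extends to a homomorphism $\iota_\beta:GL_{d_\beta}\to L$ whose image centralizes the other factors.

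Fix a pinning of $M$ over $W$. Let $\mathfrak b$ be the Lie algebra of its Borel subgroup, and let $e$ be the sum of the negative simple root vectors. In pretty good characteristic, $e+\mathfrak b$ is the product of the unipotent radical with a Kostant slice; see \cite{AFV,Ri}. The projection to the slice depends only on the invariants of an element, as one checks in characteristic zero. It therefore defines a map $\ft/\Omega_L\to\mathfrak m$. Let $\gamma\in\mathfrak m(\bK(S))$ be the image of $\mathbf a$.

After a Weyl conjugation we may assume that $L$ is standard. Let $\delta_L$ be the element with invariants $\mathbf a$ in the Kostant slice of $L$. Each of its blocks has a cyclic vector. By Lemma \ref{leading}, $\ad\delta_L$ is invertible on the root spaces outside $L$. So $\delta_L$ is conjugate to the element of $e+\mathfrak b$ obtained by adding the remaining negative simple root vectors. Thus
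\[
\gamma=\Ad(h)\delta_L,\qquad h\in M(\bK_m(S_{k'})).
\]
At the generic point, $\delta_L$ is regular semisimple. Comparing invariants there gives $h^{-1}g(h)\in Ln_g^{-1}$ for $g\in\Gamma$. Here $n_g$ represents the element of $\Omega_M$ that defines the twisted action.

\section{Generalized affine Springer fibers}

\subsection{Systems}
From now on we work over $\bar S$. Let $G'$ be a subordinate group having $M$ as a Levi subgroup. Let $J\supset L$ be a Levi subgroup of $G'_{\bW}$ whose roots are stable under the twisted action. Put
\[
J^+=\{(x,\zeta)\in G'\times\mu_m: x\in Jn_\zeta^{-1}\},\qquad \omega(\zeta)=(h^{-1}\zeta(h),\zeta).
\]
For $m\mid N$, a \emph{type} is a homomorphism $\rho:\mu_N\to J^+$ over $\bW$ that lifts $\mu_N\to\mu_m$. The kernel of the latter map is denoted by $D$. Put
\begin{align*}
\cI_\rho&=\{g\in J(\bK_N):\omega(\zeta)\zeta(g)=g\rho(\zeta)\},\\
\cP_\rho&=\{g\in J(\bO_N):\rho(\zeta)\zeta(g)=g\rho(\zeta)\}.
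\end{align*}
The equations are imposed for the universal point $\zeta$ of $\mu_N$. The group $H=Z_J(\rho)$ is smooth, with reductive identity component \cite[A.8]{CGP}.

A \emph{system} consists of a $J^+$-module $\bV=\bigoplus\bV_a$ that is free over $\bW$, rational \emph{levels} $l_a$, and a vector $\bv\in\bV(\bK_m(\bar S))$ with $\omega(\zeta)\zeta(\bv)=\bv$. When all $Nl_a$ are integers, put
\[
X(\rho)=\{g\in\cI_\rho:\ord g^{-1}\bv_a\ge l_a\text{ for all }a\}/\cP_\rho.
\]
We consider only systems whose inequalities bound $\Ad(g^{-1})\delta_L$ modulo the center of $\fj=\op{Lie}J$. The coefficient of $t^{l_a}$ in $g^{-1}\bv_a$ lies in a weight space $V_a$ of $\rho$ on $\bV_a\otimes\bar k$. With $V=\bigoplus V_a$, we obtain a map
\[
\res:X(\rho)\to[V/H],
\]
whose target does not depend on $z$. We call the system \emph{steady} if $R\pi_!\res^*\cF$ is constant for every type and every equivariant constructible $\Lambda$-sheaf $\cF$ on $V$.

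\begin{lemma}\label{geom}
For fixed $N$, the disjoint union of the $X(\rho)$ over the conjugacy classes of types is closed in $\Gr_J$. Each $X(\rho)$ lies in the union of the translates of a bounded subscheme by $\eta(t^{1/m})$, for $\eta\in X_*(Z(L))$. In particular it is a separated scheme of finite dimension, locally of perfectly finite type.
\end{lemma}

\begin{proof}
Embed $J^+$ in $GL(E)$. Call $g\in\Gr_J$ \emph{equivariant} if its lattice is graded for the action $\omega(\zeta)\zeta$ of $\mu_N$. This is a closed condition, as are the inequalities. For such a $g$, the cocycle $g^{-1}\omega(\zeta)\zeta(g)$ is integral, and it reduces modulo $u$ to a homomorphism $\mu_N\to J^+$.

Homomorphisms from $\mu_N$ to a smooth affine group form a smooth scheme. Its orbits under conjugation are open and closed, with smooth orbit maps \cite[XI]{SGA}. So the reduction is \'etale locally conjugate to a type $\rho$. Since $\mu_N$ is linearly reductive, Hensel's lemma gives a representative of $g$ in $\cI_\rho$. It also shows that $\cP_\rho\to H$ is surjective.

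The cyclic group $\rho(D)$ lies in a maximal torus of $J$: use \cite[A.2]{CGP} for its infinitesimal part, in the centralizer of its \'etale part. Thus $\r|_D$ is the restriction of a cocharacter $\eta$, and $g\eta(u)^{-1}$ is defined over $\bK_m$. So it is enough to bound the points $g\in J(K)$, uniformly over the geometric fibers $K$ of $\bK_m$.

Use the Iwasawa decomposition to take $g=lv$, with $l\in L(K)$ and $v$ in a unipotent radical $U$. In each block, the lattice defined by $l$ is stable under $t^Cx$, for a fixed $C$. The order generated by $t^Cx$ contains a fixed power of $t$ times the valuation ring of $\cA_\beta$. Hence $l$ is bounded modulo $Z(L)$. The determinant of $\ad\delta_L$ on $\fu$ has fixed order, so induction along the central series bounds $v$. Finally, the translates of a bounded subscheme form a locally finite family.
\end{proof}

\subsection{Moving in an apartment}
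Let the levels vary as $l_a(s)=l_a+e_as$, with integers $e_a\ge0$ and $s\in[s_0,s_1]\cap\bQ$. Fix a type $\rho$ and a maximal torus $A$ of its centralizer. Write $y\in X_*(A)_\bQ$ as $\eta/N'$, with $N'=eN$ sufficiently divisible. Put $\rho_y(\zeta)=\rho(\zeta^e)\eta(\zeta)^{-1}$. Then $A$ is also a maximal torus of $H_y=Z_J(\rho_y)$.

Right multiplication by $\eta(t^{1/N'})^{-1}$ identifies $\cI_\rho$ with $\cI_{\rho_y}$. So the space $X(y,s)$ of type $\rho_y$ at level $s$ is
\[
\{g\in\cI_\rho:g^{-1}\bv\in\mathcal V_{y,s}\}/\cP_y.
\]
The lattice and the group are as follows. A $\rho$-equivariant vector $u^nx$, with $x$ of $A$-weight $\chi$, has order $\psi(y)=n/N+\langle\chi,y\rangle$ at $y$. The lattice $\mathcal V_{y,s}$ is spanned by those with $x\in\bV_a$ and $\psi(y)\ge l_a(s)$. The group $\cP_y$ consists of the $\rho$-equivariant points of $J$ that are units of the order in $\op{End}E$ defined by $\psi(y)\ge0$.

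Cut $X_*(A)_{\mathbb R}\times[s_0,s_1]$ by all the hyperplanes $\psi(y)=l_a(s)$ and $\psi(y)=0$ that occur here. We may assume that $E$ contains the trivial representation, so that the facets are bounded. The arrangement is periodic in $y$. Hence only finitely many values of $s$ occur at its vertices.

Let $(y',s')$ lie in the closure of the facet of $(y,s)$, and let $H',V'$ be its data. Put $\lambda=y-y'$ and $P=P_{H'}(\lambda)$. Let $V'_\ge$ be the sum over $a$ of the subspaces of $V'_a$ of $\lambda$-weight at least $e_a(s-s')$. Comparison of signs shows that $\cP_y$ is the preimage of $P$ in $\cP_{y'}$, and that $\mathcal V_{y,s}$ is the preimage of $V'_\ge$ in $\mathcal V_{y',s'}$. Likewise $H_y$ is the centralizer of $\lambda$, and $V$ is the part of $V'_\ge$ where the weights are exactly $e_a(s-s')$. We obtain maps
\[
[V/H_y]\xleftarrow{\ b\ }[V'_\ge/P]\xrightarrow{\ a\ }[V'/H'],
\]
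with $a$ proper and $X(y,s)=X(y',s')\times_{[V'/H']}[V'_\ge/P]$. By base change,
\begin{equation}\label{move}
R\pi_!\res_{y,s}^*\cF=R\pi_!\res_{y',s'}^*Ra_!b^*\cF.
\end{equation}

\subsection{Raising the levels}
Let $\lambda$ be a rational cocharacter of $H$, and write $P=P_H(\lambda)=Z_H(\lambda)\ltimes U$. Let $V_\ge$ be the sum of the subspaces of $V_a$ of weight at least $e_a$. Let $Y\mapsto Y_0$ be its projection to the weights exactly $e_a$. Let $\cC\subset V$ be closed and $H$-stable. We say that $\lambda$ \emph{raises} $Y\in\cC$ if
\begin{enumerate}
\item[(i)] $Y\in V_\ge$ and $Z_H(Y)\subset P$;
\item[(ii)] every $Y'\in\cC\cap V_\ge$ with $Y'_0=Y_0$ lies in $U\cdot Y$;
\item[(iii)] $Z_U(Y)$ is connected.
\end{enumerate}
These are conditions on $\bar k$-points.

\begin{prop}\label{raise}
Suppose that for every $s<s_1$ and every type, $\res$ takes values in a closed $H$-stable subvariety $\cC$ with finitely many orbits, all of whose points can be raised. If the system is steady at $s_1$, then it is steady at $s_0$.
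\end{prop}

\begin{proof}
Call $(y,s)$ bad if $R\pi_!\res^*\cF$ fails to be constant for some $\cF$. No point with $s=s_1$ is bad. We claim that a bad point $(y,s)$ gives another one with larger $s$.

Filtering by the orbits in $\cC$, we may assume that $\cF$ is extended by zero from one orbit $H\cdot Y$. It then corresponds to a representation of $\pi_0Z_H(Y)$. Conjugate $Y$ so that it is raised by some $\lambda\in X_*(A)_\bQ$. By (i)--(iii), the map $Z_H(Y)\to Z_H(\lambda,Y_0)$ is surjective with connected kernel. So our representation defines a sheaf on the $Z_H(\lambda)$-orbit of $Y_0$. Let $\cF_0$ be its extension by zero.

By (ii), the preimage of this orbit in $\cC\cap V_\ge$ is $P\cdot Y$. By (i), the map from $[P\cdot Y/P]$ to $[H\cdot Y/H]$ is an equivalence on \'etale sheaves. Therefore $Ra_!b^*\cF_0$ and $\cF$ agree on $\cC$. Formula \eqref{move} shows that $(y+\varepsilon\lambda,s+\varepsilon)$ is bad for small $\varepsilon>0$. This proves the claim.

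By \eqref{move} again, all vertices of the facet of a bad point are bad. One of them has an $s$-coordinate at least as large. A bad vertex with maximal $s$ now contradicts the claim.
\end{proof}

\section{Nilpotent orbits}

\subsection{Lie factors}
Here $V$ is a weight space of $\rho$ in $\fj\otimes\bar k$, and the speed $e_a$ is $1$.

\begin{lemma}\label{lie}
The nilpotent elements of $V$ form finitely many $H$-orbits, and each of them can be raised.
\end{lemma}

\begin{proof}
For $Y=0$, take $\lambda=0$. For $Y\ne0$ we use the following facts, which hold in good characteristic \cite[\S5]{Ja}. The cocharacters $\lambda$ associated with $Y$ form one orbit under $Z_J(Y)^0$. We have $Y\in\fj(2)$ and $Z_J(Y)\subset P_J(\lambda)$. The orbit $P_J(\lambda)\cdot Y$ is dense in $\fj(\ge2)$. Since $Z_J(Y)$ is smooth, it follows that $[\fj(i),Y]=\fj(i+2)$ for $i\ge0$.

The stabilizer $\mathcal N\subset J^+$ of the line through $Y$ is an extension of $\mathbb G_m$ by a smooth group, so it is smooth. It permutes the associated cocharacters, and hence lies in $P_{J^+}(\lambda)$. It also contains the image of $\rho$. So the homomorphisms $\lambda(c)\rho\lambda(c)^{-1}$ into $\mathcal N$ have a limit at $c=0$, and this limit centralizes $\lambda$. By the rigidity of homomorphisms from $\mu_N$, the limit is conjugate to $\rho$ under $\mathcal N^0$. We may therefore choose $\lambda$ in $H$.

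Taking $\rho$-weights gives $[\op{Lie}H(i),Y]=V(i+2)$ for $i\geq0$. So $U\cdot Y$ is open in $Y+V(\ge3)$. It is also closed, as an orbit of a unipotent group. The group $Z_U(Y)$ is contracted by $\lambda$, hence connected. Thus $\lambda/2$ raises $Y$.

Finally, $Z_H(\lambda)\cdot Y$ is open in $V(2)$, so $\lambda$ determines the orbit of $Y$. Up to $H$-conjugacy there are only finitely many such $\lambda$.
\end{proof}

\subsection{Matrix factors}\label{matrix}
Let $j$ be a matrix factor whose roots in $\Phi'$ are roots of $J$. Let $\fj_j$ be the sum of $\ft_j$ and these root spaces. As a $J$-module, it is a product of matrix algebras. The group $J^+$ permutes the $\fj_j$ by automorphisms or anti-automorphisms, multiplied by Teichm\"uller scalars. The component of $\delta_L$ in $\fj_j$ gives a homomorphism
\[
\cA_j=\bK_m(\bar S)[x]/(f_j)\longrightarrow\fj_j(\bK_m(\bar S)).
\]

Choose a set of nodes that meets each branch of each tree exactly once. Give each of them a level in $[s_\nu,r_\nu]$, or the level $s_\nu$ for a leaf. We make these choices equivariantly. By Lemma \ref{deform}, $\cA_j=\prod\cA_\nu$, with idempotents $\epsilon_\nu$. This filtered algebra has the orthogonal basis $\epsilon_\nu B\phi_\nu^i$, with $i<n_\nu$.

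We form a system with one copy of $\fj_j$ for each basis element. The corresponding component of $\bv$ is the image of that element, its level is the value of that element, and its speed is $i$. The group $\mu_m$ permutes the basis up to Teichm\"uller units, so this defines a $J^+$-module with an invariant vector. We group the summands by level and speed.

The inequalities say that our homomorphism is filtered. The map $\res$ records the induced homomorphism on the graded algebra $\gr\cA_j$, which is independent of $z$. Let $\cC\subset V$ be the variety of such graded homomorphisms.

\begin{lemma}\label{mat}
Suppose that each chosen node other than a leaf has level less than $r_\nu$. Then $\cC$ has finitely many orbits, and each of its points can be raised.
\end{lemma}

\begin{proof}
Let $X$ be the symbol of $\phi_\nu$ in $\gr\cA_\nu$. Then $X^{n_\nu}=0$, and the quotient by $X$ is $\Delta_\nu$. Let $\theta$ be a homogeneous lift of a generator of $\Delta_\nu$. We obtain an isomorphism of graded $\bar k$-algebras
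\[
\gr\cA_\nu\simeq\bar k[\theta^{\pm1}][X]/(X^{n_\nu}).
\]
At the starting level of a wild node, the element $t$ need not lie in $\bar k[\theta^{\pm1}]$. This is harmless, because we shall use only maps that are linear over the whole algebra.

First impose equivariance only under $D$. Since $\rho(D)$ lies in a torus, it grades the standard module of each matrix algebra in $\fj_j$. A point $Y\in\cC$ is then a structure of graded $\gr\cA_j$-module on a fixed graded $\bar k[t^{\pm1/m}]$-module. Such a module is a sum of graded Jordan blocks for $X$. So there are finitely many isomorphism classes.

Consider the monodromy filtration of $X$. It is the unique decreasing filtration that $X$ raises by $2$ and for which each $X^i:\gr^{-i}\to\gr^i$ is an isomorphism. It consists of graded submodules, and it is compatible with duality. Let $U_D$ be the unipotent radical of its stabilizer in $Z_J(D)$. The cocharacters $\lambda$ of the special linear groups that split it, compatibly with the grading, form a $U_D$-torsor. For each of them, $\epsilon_\nu B\phi_\nu^i$ acts with weights at least $2i$. Moreover, every element that fixes $Y$ preserves the filtration.

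Suppose that $Y'$ satisfies the same weight conditions and that $Y'_0=Y_0$. Then $Y'$ has the same monodromy filtration as $Y$, with the same associated graded module over $\bar k[\theta^{\pm1}][X]$. A Jordan basis identifies each of the two modules with this associated graded module, by a map that induces the identity on graded pieces. The resulting isomorphism from $Y$ to $Y'$ is linear over $\gr\cA_j$. In particular it commutes with $t^{1/m}$, so it lies in $U_D$. These isomorphisms form a torsor under $Z_{U_D}(Y)$. This group is $1$ plus a nilpotent algebra, so it is connected.

It remains to take fixed points under the cyclic group $\mu_N(\bar k)$, whose order is prime to $p$. Such a group has a fixed point on any equivariant torsor under a connected unipotent group, and its fixed points in that group are connected. So $\lambda$ can be chosen in $H$, and $\lambda/2$ satisfies (i)--(iii). Its first cohomology with values in any linear algebraic group is finite. Hence each $Z_J(D)$-orbit contributes finitely many $H$-orbits.
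\end{proof}

The cocharacters given by the two lemmas lie in disjoint sets of simple factors of $J$. Their sum therefore raises the points of a direct sum of the two kinds of system, and the number of orbits remains finite.

\section{Constancy}

\subsection{}
Let $X_\gamma$ be the affine Springer fiber of $\gamma$ in $G'$, formed with $\bO$ and $\bK$. It is defined over $S$ by the condition $\Ad(g^{-1})\gamma\in\mathfrak g'(\bO)$.

\begin{thm}\label{constancy}
For $\pi:X_\gamma\to\bar S$, the complex $R\pi_!\Lambda$ is constant.
\end{thm}

\subsection{A path of systems}
We define a system for each rational time $s\ge0$. A Lie factor $j$ is \emph{current} from its birth level until time $r_j$. It is then replaced by the summands born from it. A matrix factor is current from its birth level on, and it carries a set of current nodes, at first its root. The level of each current node other than a leaf grows at unit speed. When this level reaches $r_\nu$, the node is replaced by its children, at their starting levels. There are finitely many replacements.

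Let $J$ be the Levi subgroup of $G'$ whose roots are those of $\Phi'$ in the current factors. A current Lie factor $j$ contributes the sum $\fj_j$ of $\ft_j$ and its root spaces in $\fj$, with the component of $\delta_L$, at level $s$. The matrix factors contribute the system of \ref{matrix}.

At time $0$ we have $J=G'$. The map $g\mapsto h^{-1}g$ identifies $X_\gamma$ with $X(\rho)$, for the type $\rho$ whose first component is trivial. It is therefore enough to show that all these systems are steady. We go backwards in time.

Between two replacements, Lemma \ref{leading} shows that the Lie components of $\res$ are nilpotent. So Proposition \ref{raise} applies, by Lemmas \ref{lie} and \ref{mat}.

Replacing a node by its children does not change the filtered algebra, by Lemma \ref{deform}. It leaves $X(\rho)$ unchanged, and it changes $\res$ by a linear isomorphism independent of $z$.

\subsection{Descent}
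Suppose that Lie factors are replaced at time $r$, and let $J_1\subset J$ be the new Levi subgroup. Choose a parabolic subgroup $J_1U$ of $J$. Let $x$ be $t^{-r}$ times the component of $\delta_L$ in these factors.

Write a geometric point of $X(\rho)$ as $lv$, with $l\in J_1$ and $v\in U$. Then $\Ad(l^{-1})x$ is integral. By Lemma \ref{leading}, it acts on $\fu$ with unit determinant. Induction along the central series shows that $v$ is integral. So the point lies in $\Gr_{J_1}$, where it is again equivariant.

A closed immersion of perfect schemes that is bijective on points is an isomorphism. Thus $X(\rho)$ is a disjoint union of spaces attached to types of $J_1$. On these spaces the old inequalities are equivalent to the new ones. Indeed, the new central components are automatically of order at least $r$, and for a new matrix factor the inequality for $x$ implies those for its powers.

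The new central components have constant coefficients at level $r$. Hence the old map $\res$ is the composite of the new one with a morphism of quotient stacks that is independent of $z$. So steadiness of the new system implies steadiness of the old one.

\subsection{The last system}
At the end only leaves remain. The idempotents $\epsilon_\beta$ are integral at each point $g$ of $X(\rho)$, so $g\in\Gr_L$. Use a cyclic vector to identify the standard module of the block $\beta$ with $\cA_\beta$.

At a geometric point, a $D$-equivariant $g$ defines an additive norm on the field $\cA_\beta$, up to a constant. The inequalities say that multiplication by $a$ raises this norm by at least $v(a)$. Applying this also to $a^{-1}$, we see that the norm is the valuation. Let $g_\beta$ be the matrix with columns $t^{-v(B)}B$, for $B\in\cB_\beta$. The $D$-equivariant points satisfying the inequalities thus form the disjoint union of the sections
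\[
\eta(u)\prod_\beta\iota_\beta(g_\beta),\qquad \eta\in X_*(Z(L)).
\]
The group $\mu_N(\bar k)$ permutes these sections. Hence $X(\rho)$ is a disjoint union of copies of $\bar S$.

Let $Y$ be a value of $\res$, computed with a representative in $L$. An element of $Z_H(Y)$ commutes with the idempotents, so it lies in $L$. It commutes with $\rho(D)$, and $L_{\rm der}=\prod SL_{d_\beta}$. So it acts on each block through a degree zero automorphism of a graded $\Delta_\beta$-module of rank one, that is, through a scalar. Therefore $Z_H(Y)=Z(L)^{\mu_m}$.

All the orbits that occur have the same dimension, so each copy of $\bar S$ maps into a single orbit. The group $\pi_0(Z(L)^{\mu_m})$ has order prime to $p$, so every torsor under it on $\bar S$ is trivial. Thus $\res^*\cF$ is constant on each copy. The last system is steady, and Theorem \ref{constancy} follows. \qed

\section{Weights}

\subsection{Truncation}
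In this section parabolic subgroups $Q=M_QU_Q$ of $G'$ contain $M$ and are defined over $W$. Put $\fa=\fa_M/\fa_{G'}$. For a geometric point $g\in U_Q\,l\,G'(\bO)$ with $l\in M_Q$, define $x_Q(g)$ by $\langle\chi,x_Q(g)\rangle=\ord\chi(l)$, for the rational characters $\chi$ of $M_Q$.

The points $x_P(g)$, for $M_P=M$, form a positive orthogonal family. Arthur's weight $v_M(g)$ is the volume of their convex hull in $\fa$ \cite{Ar1}. For $\xi\in\fa$, let $X_\gamma^\xi$ be the set of $g\in X_\gamma$ for which this hull contains $\xi$. For $M=G'$ it is all of $X_\gamma$.

For $Q$-dominant $\chi$, the number $-\langle\chi,x_Q(g)\rangle$ is the order of $g^{-1}$ applied to a highest weight vector. So upper bounds on $\langle\chi,x_Q\rangle$ are closed conditions, and $X_\gamma^\xi$ is open in $X_\gamma$.

\begin{lemma}\label{stratum}
Each level set $Z=\{g\in X_\gamma:x_Q(g)=x\}$ has constant $R\pi_!\Lambda$.
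\end{lemma}

\begin{proof}
On $Z$ the Pl\"ucker vector of $Q$ has constant order. So $Z$ is identified with an open and closed part of the affine Springer fiber of $\gamma$ in $Q$. It maps to an open and closed part of the affine Springer fiber in $M_Q$, to which Theorem \ref{constancy} applies.

Filter $U_Q$ by a central series with vector group quotients. Our map becomes a tower. Each step is a torsor under $\varphi^{-1}\mathcal N/\mathcal N$. Here $\varphi$ is the action of $\ad\gamma$ on the loop space of a graded piece of $\fu_Q$, and $\mathcal N$ is the $\varphi$-stable lattice defined by the point of the base. The map $\varphi$ is invertible by Lemma \ref{leading}. It suffices to show that the direct image with compact support of each step is a shift of $\Lambda$.

For lattices $\mathcal N'\subset\mathcal N$, the group $\mathcal N/\mathcal N'$ has perfect affine spaces as fibers. It therefore has a single nonzero direct image with compact support, which we denote by $o(\mathcal N,\mathcal N')$. Translations act trivially on this sheaf. So a Zariski locally trivial torsor under the group has the same direct image, and our torsors are of this kind. In particular $o$ is multiplicative for chains of lattices. It is trivial for the pair $(\mathcal N,t^c\mathcal N)$, which gives an iterated extension of vector bundles. Thus $o$ is always invertible, and it extends multiplicatively to all pairs of lattices.

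Let $\mathcal N_0$ be the standard lattice. Then
\[
o(\varphi^{-1}\mathcal N,\mathcal N)\simeq
o(\varphi^{-1}\mathcal N,\varphi^{-1}\mathcal N_0)\otimes o(\varphi^{-1}\mathcal N_0,\mathcal N_0)\otimes o(\mathcal N_0,\mathcal N).
\]
The outer factors cancel, by means of $\varphi$. The middle factor comes from an invertible sheaf on $\bar S$. That sheaf is trivial at the generic point, because connected unipotent groups over a perfect field are split. As $\bar S$ is normal, it is trivial.
\end{proof}

\begin{thm}\label{trunc}
For every $\xi$, the family $X_\gamma^\xi\to\bar S$ has constant $R\pi_!\Lambda$.
\end{thm}

\begin{proof}
We may fix the locally constant function $x_{G'}$. Let $\chi_{Q'}$ be the fundamental weight of a maximal parabolic subgroup $Q'$. Let $Z_Q$ be the closed subset on which $\langle\chi_{Q'},x_{Q'}-\xi\rangle<0$ for all maximal $Q'\supset Q$. Lower bounds on these functions exhaust $Z_Q$ by open subsets, each of which is a finite union of level sets of $x_Q$. By Lemma \ref{stratum}, $Z_Q$ has constant $R\pi_!\Lambda$.

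The proper parabolic subgroups index the simplices of a triangulation of the unit sphere of $\fa^*$. This gives a complex of sheaves extended by zero,
\[
0\to\Lambda_{X_\gamma^\xi}\to\Lambda_{X_\gamma}\to\bigoplus_{\op{corank}Q=1}\Lambda_{Z_Q}\to\bigoplus_{\op{corank}Q=2}\Lambda_{Z_Q}\to\cdots.
\]
We claim that it is exact. Fix $g$. The function $\chi\mapsto\max_P\langle\chi,x_P(g)-\xi\rangle$ is convex, and linear on each chamber. The set where it is negative is empty exactly when $g\in X_\gamma^\xi$. Otherwise this set meets the sphere in a contractible set. The latter retracts onto the full subcomplex spanned by the negative vertices, whose augmented cochain complex is the stalk at $g$. This proves the claim. The theorem now follows from Theorem \ref{constancy}.
\end{proof}

\section{The Fundamental Lemma}

\subsection{Centralizers}\label{cent}
For $z=0,1$, let $T_z$ be the centralizer of $\gamma_z$. The polynomials $f_\beta$ define totally ramified extensions of $p$-power degree. So wild inertia is transitive on each block at both ends. Its coinvariants on $X_*(T_z)$ are $\pi_1(L)$, since the maps $\iota_\beta$ express each coroot of $L$ in the form $(g-1)\eta$. Its invariants are $X_*(Z(L))$. Writing $I$ for inertia, we see that the groups
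\[
\cL=X_*(T_z)^I,\qquad X_*(T_z)_I,\qquad H^1(F_z,T_z)=\pi_1(L)_{\Gamma,\rm tors}
\]
do not depend on $z$.

These groups are realized in the family. An element $\eta\in\cL$ acts freely on $X_\gamma$ through $h\eta(t)h^{-1}$. Next, $\pi_1(L)$ is generated by the classes of central elements $\eta(t^{1/m})$ and of elements $\iota_\beta(\theta_\beta)$, where $\theta_\beta\in\cA_\beta^\times$ is a monomial of least positive value. Conjugate a product of these by $h$, and take its norm to $\bK(\bar S)$. We obtain elements $b\in M(\bK(\bar S))$ that centralize $\gamma$ and have any prescribed Kottwitz invariant in $X_*(T_z)_I$, at both ends simultaneously.

\subsection{Weighted orbital integrals}
The $M(F_z)$-classes in the stable class of $\gamma_z$ are indexed by those $\tau\in H^1(F_z,T_z)$ that die in $\pi_1(M)_\Gamma$ \cite{Ko}. Let $\gamma_{z,\tau}$ represent $\tau$, and put
\[
O_M^{G'}(\gamma_{z,\tau})=\int_{T_z(F_z)\backslash G'(F_z)}\mathbf 1_{\mathfrak g'(O_{F_z})}(\Ad(g^{-1})\gamma_{z,\tau})\,v_M(g)\,dg.
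\]
The hyperspecial subgroup has volume $1$. The measure on $T_z(F_z)$ gives covolume $1$ to $\cL^\sigma$, where $\sigma$ denotes Frobenius. The measure on $\fa$ is the same for both fields.

\begin{prop}\label{count}
We have $O_M^{G'}(\gamma_{0,\tau})=O_M^{G'}(\gamma_{1,\tau})$.
\end{prop}

\begin{proof}
Choose $b$ as in \ref{cent} with class $\tau$, and put $\sigma'=b\sigma$. At either end, $b=y^{-1}\sigma(y)$ for some $y\in M(\breve F_z)$, by \cite{Ko}. We may take $\gamma_{z,\tau}=\Ad(y)\gamma_z$. Multiplication by $y$ identifies $(X_{\gamma_z},\sigma')$ with $(X_{\gamma_{z,\tau}},\sigma)$, and it preserves $v_M$. Since $\tau$ is torsion, $\sigma'$ preserves each $X^\xi_{\gamma_z}$. Let $\cL_0$ be the kernel of $\cL\to\fa$. Unfolding the volume $v_M$ gives
\[
O_M^{G'}(\gamma_{z,\tau})=\sum_{g\in\cL^\sigma\backslash X_{\gamma_z}^{\sigma'}}v_M(g)
=\int_{\fa/\cL^\sigma}\#\bigl(\cL_0^\sigma\backslash(X_{\gamma_z}^\xi)^{\sigma'}\bigr)\,d\xi.
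\]
We compare the integrands.

In Lemma \ref{geom}, equivariance bounds $\eta$ modulo the invariants of inertia. So $\cL\backslash X_\gamma$ is quasi-compact. The differences $x_P-x_{P'}$ are then bounded, and so each $x_P$ is bounded in $\fa$ on $X_\gamma^\xi$. Hence $n\cL_0\backslash X_\gamma^\xi$ is a separated algebraic space of perfectly finite type, for every $n\ge1$. Its $R\pi_!\Lambda$ is constant, by Theorem \ref{trunc} and the spectral sequence for the homology of $n\cL_0$. The resulting isomorphisms between the stalks at $0$ and $1$ commute with $\sigma'$ and with change of coefficients. By the Lefschetz formula, the two fibers have the same number of $\sigma'$-fixed points.

A fixed $\cL_0$-orbit has an invariant in $\cL_0/(\sigma-1)\cL_0$, given by $\sigma'g=\eta g$. Only finitely many invariants occur. Choose $n$ so that none of the nonzero ones is divisible by $n$. Then every fixed $n\cL_0$-orbit lies in the $\cL_0$-orbit of a fixed point. The number of fixed $n\cL_0$-orbits is therefore the integrand multiplied by $\#(\cL_0/n\cL_0)^\sigma$. This factor is the same at both ends.
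\end{proof}

\subsection{The main theorem}
We recall the weighted fundamental lemma for Lie algebras \cite[Conj.~5.1]{Ar2}, \cite{CHL}. Let $M$ be a Levi subgroup of $G$, and let $M'$ be an unramified elliptic endoscopic group of $M$. Let $\delta$ represent a $G$-regular stable class of $\mathfrak m'$. The endoscopic datum gives a character $\kappa$ of $X_*(T)$ that is invariant under the twisted action. As in \cite{CHL}, we normalize the transfer factor by the Kostant section. With $D^G$ the Weyl discriminant, put
\[
J^G_{M,M'}(\delta)=|D^G(\delta)|^{1/2}\sum_\tau\kappa(\tau)\,O_M^G(\gamma_\tau).
\]
The assertion is that
\begin{equation}\label{wfl}
J^G_{M,M'}(\delta)=\sum_{G'\in\mathcal E_{M'}(G)}\iota_{M'}(G,G')\,s^{G'}_{M'}(\delta).
\end{equation}
Each $s^{G'}_{M'}$ is a recursively defined linear combination of terms $J^{G''}_{M',M'}$. The groups and coefficients depend only on root data. The case $M=G$ is the ordinary fundamental lemma. Changing the measure on the torus multiplies all terms by the same constant.

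\begin{thm}[Transfer of affine Springer fibers]\label{main}
Assume that $p$ is pretty good for $G$. Let $F,F'$ be any two local fields with residue field $k$. Let $\delta$ represent an integral regular semisimple stable class over $F$, with arbitrary ramification.

There is such a class $\delta'$ over $F'$ with the following properties. The two twisted actions have the same coinvariants on $X_*(T)$ under wild inertia, with the same tame action. Let $G'$ and its Levi subgroup $M$ be subordinate to $\delta$. Then they are subordinate to $\delta'$, and the Kostant representatives $\gamma,\gamma'$ in $\mathfrak m$ satisfy:
\begin{enumerate}
\item For all $\xi$, $i$ and $n$, there is an isomorphism of geometric cohomology
\[
H^i_c(X^\xi_\gamma,\bZ/\ell^n)\simeq H^i_c(X^\xi_{\gamma'},\bZ/\ell^n).
\]
It commutes with Frobenius, and with the kernel of the map from $X_*(T)_I$ to $\fa$, acting through the centralizers.
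\item $O_M^{G'}(\gamma_\tau)=O_M^{G'}(\gamma'_\tau)$ for every rational class $\tau$ in the stable class.
\item The ratio $|D^{G'}(\delta)|/|D^{G'}(\delta')|$ does not depend on $G'$.
\end{enumerate}
\end{thm}

\begin{proof}
By passing through $k((t))$, we may assume that $F,F'$ are $F_0,F_1$ in some order. Take for $\delta'$ the other end of the family of \ref{family}. The two twisted actions agree modulo $\Omega_L$, which lies in the Weyl group of every subordinate group. With \ref{cent}, this gives the first assertions.

Part (1) follows from Theorem \ref{trunc} and \ref{const}, because Frobenius and the elements $b$ act on the whole family. Part (2) is Proposition \ref{count}. By Lemma \ref{leading} and its proof, the roots of $\Phi'\setminus\Phi_L$ contribute equally to the two discriminants. So the ratio in (3) equals the one for $L$.
\end{proof}

\begin{thm}[Transfer Principle for the weighted Fundamental Lemma]\label{transfer}
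Assume that $p$ is pretty good for $G$, and let $M,M'$ be as above. If \eqref{wfl} holds for all $\delta$ over one local field with residue field $k$, then it holds for all $\delta$ over every local field with residue field $k$.
\end{thm}

\begin{proof}
If $\delta$ is not integral, all the terms vanish. Otherwise choose a partner $\delta'$ over the field where the identity is known. The character $\kappa$ factors through the common coinvariants. By Theorem \ref{main}, each term $J$ at $\delta$ equals the corresponding term at $\delta'$ multiplied by one nonzero constant. The identity \eqref{wfl} is linear and homogeneous in these terms.
\end{proof}

A prime that does not divide $|\Omega|$ is pretty good. So the theorem contains both transfer theorems of \cite{CHL}. Its hypothesis involves a single field and a single form of the group.

\section{The range of primes}\label{range}

\subsection{Root values do not suffice}
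Let $G=GL_p$ with $p$ odd. Let $\gamma$ have characteristic polynomial $x^p-p$ over $\bQ_p$. Over $\mathbb F_p((t))$, let $\theta^p+t\theta-t=0$, and let $\gamma'$ be multiplication by $\theta^2/2$. In both cases the eigenvalues can be indexed by $\mathbb F_p$ so that their differences have leading terms
\[
(i-j)\,(-t)^{1/(p-1)}\,t^{1/p},
\]
with $t=p$ in the first case.

The element $\gamma$ generates a maximal order, so $X_\gamma$ is discrete. On the other hand, $\gamma'$ preserves every lattice between $\theta^2\bar k[[\theta]]$ and $\bar k[[\theta]]$. So $X_{\gamma'}$ contains a projective line. Thus the leading terms of the root values, which suffice in the tame case, cannot be used to match wild elements.

Our construction matches $x^p-p$ instead with the separable polynomial $x^p+tx-t$, for example. The two discriminants have orders $2p-1$ and $p$. This is why the constant in Theorem \ref{main}(3) is needed.

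\subsection{The remaining primes}
Theorem \ref{main} cannot hold for all primes. For $Sp_{2n}$ in characteristic $2$, the long roots vanish on $\ft$. There are then no regular semisimple elements, and a class over $\bQ_2$ has no partner. So the range of primes in Theorem \ref{main} is exact for symplectic groups. For general linear and unitary groups no prime is excluded. We do not know whether a suitable statement holds at the excluded primes for the other groups.

\end{document}
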